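# Heat decay on one-forms of nilpotent groups: irrational, oscillating and uncomputable exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a nilpotent group, heat decay on functions is governed by an integer, the degree of growth. We determine all sufficiently large values of the corresponding exponent $\alpha_1$ on one-forms. A large real number is $\alpha_1$ of a finitely generated torsion-free nilpotent group if and only if it is the lower limit of a computable sequence of rationals. Groups of class two suffice. In particular, the Lott–Lück rationality conjecture fails for closed nilmanifolds. We also show that the lower limit defining $\alpha_1$ need not be a limit, and that no algorithm computes $\alpha_1$.

## 1. Introduction

Let $G$ be a simply connected nilpotent Lie group with a left-invariant metric, and let $\Delta$ be the Hodge Laplacian on $L^2$ one-forms. Let $F(\lambda)$ be the trace, on the diagonal, of the kernel of the spectral projection of $\Delta$ for $(0,\lambda^2]$, restricted to coclosed forms. The corresponding heat trace is $\Theta(t)=\int\exp(-t\lambda^2)\,dF(\lambda)$. The Novikov–Shubin invariant on one-forms is
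$$
\alpha_1(G)=\liminf_{\lambda\to0}\frac{\log F(\lambda)}{\log\lambda}=\liminf_{t\to\infty}\frac{-2\log\Theta(t)}{\log t}.\tag{1}
$$
Both expressions equal $\sup\{\beta:F(\lambda)=O(\lambda^\beta)\}$.

If $\Gamma\subset G$ is a lattice, this number is a homotopy invariant of the nilmanifold $\Gamma\backslash G$ [GS], and we write $\alpha_1(\Gamma)$. Every finitely generated torsion-free nilpotent group is such a lattice. We use the indexing of [Ru]; in [Lü] the same number is called $\alpha_2$.

The exponent $\alpha_0$ on functions is the degree of growth [VSC], so it can be read from the lower central series. Rumin [Ru] posed the problem of finding a geometric interpretation of $\alpha_1$.

**Previous results.** Lott [Lo] computed $\alpha_1=2$ for the three-dimensional Heisenberg group. Rumin [Ru] proved that, for a Carnot group, $1+\alpha_0/\alpha_1$ lies between the least and the greatest weight of a defining relation. For two-step groups this gives $\alpha_0/2\le\alpha_1\le\alpha_0$. He computed $\alpha_1$ when all relations have the same weight, and in further cases by hypoellipticity. All these values are rational. See [Hö] for later work.

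Lott and Lück [LL] conjectured that the finite Novikov–Shubin invariants of closed manifolds are positive rational numbers. This holds for virtually abelian fundamental groups [Lo]. Grabowski [G2] disproved rationality using the lamplighter group, and counterexamples to positivity appear in [G3, KV]. These examples come from specially chosen elements of group rings of exponential growth. They do not concern the invariants of the group itself.

To my knowledge, no irrational value was known for a closed aspherical manifold or over a nilpotent group. Rumin [Ru, §1] also remarks that no geometric example seems to be known in which the lower limit in (1) is not a limit.

**New results.**

**Theorem 1.** *There is $\alpha_*\in\frac12\mathbb N$ such that, for every real $\alpha\ge\alpha_*$, the following are equivalent.*

1. *$\alpha=\alpha_1(\Gamma)$ for a finitely generated torsion-free nilpotent group $\Gamma$.*
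2. *$\alpha=\alpha_1(\Gamma)$ for such a group of class two.*
3. *$\alpha$ is the lower limit of a computable sequence of rationals.*

*If the sequence converges, $\Gamma$ can be chosen with $\Theta(t)=t^{-\alpha/2+o(1)}$. If no lattice is required, every real $\alpha\ge\alpha_*$ equals $\alpha_1(G)$ for some two-step Lie group $G$.*

Thus $\alpha_*+\sqrt2$, $\alpha_*+\pi$, and some uncomputable numbers are Novikov–Shubin invariants of closed nilmanifolds.

**Theorem 2.** *(a) There is a closed two-step nilmanifold for which neither quotient in (1) has a limit.*

*(b) No algorithm computes $\alpha_1(\Gamma)$ to within $1/2$ from a presentation of $\Gamma$, even for torsion-free nilpotent groups of class two and of one fixed Hirsch length.*

So there can be no effective analogue for $\alpha_1$ of the formula for $\alpha_0$.

The existence statements come from a more precise result. Call $j:\mathbb N\to\mathbb N$ *admissible* if $j(0)=0$, $j(\ell+1)-j(\ell)\in\{0,1\}$, and a Turing machine computes $j(\ell)$ from $\ell$, in binary, in space $O(\log(\ell+2))$.

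**Theorem 3.** *There are $\alpha_*\in\frac12\mathbb N$, an integer $b\ge3$, and a computable sequence of rational two-step nilpotent Lie algebras $\mathfrak g_e$, all of the same dimension and growth, with the following property. From a program for an admissible $j$ one can compute $e$ such that the group $G_e$ satisfies, for small $\lambda$,*
$$
(\log1/\lambda)^{-C}\,\lambda^{\alpha_*}2^{-b\,j(\ell)}\le F(\lambda)\le C\lambda^{\alpha_*}2^{-b\,j(\ell)},\qquad \ell=\lfloor\tfrac12\log_2(1/\lambda)\rfloor .
$$
*The same bounds hold for $\Theta(\lambda^{-2})$. The constant $C$ may depend on $j$.*

The number $\alpha_*$ is effective but large. I do not determine the values below it.

**Method.** In §2 we encode a universal machine in a first-order system of creation and annihilation operators. In §3 the rows of this system become quadratic relations of a two-step group. We give the group a center whose dimension is quadratic in a parameter $m$. Every loss in our estimates has an exponent at most linear in $m$, so degenerate representations are negligible when $m$ is large. Sections 4 and 5 prove the matching bounds on $F$, and §6 deduces the theorems.

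Holomorphic vacuum states as a source of slow heat decay appear in Rumin's study of $H$-type groups [Ru, §5.2.2]. The idea of encoding machines in equivariant operators is Grabowski's [G1], in the setting of wreath products. The form of Theorem 1 is modeled on [HM].

## 2. A universal system of oscillators

Let $|n\rangle$, $n\in\mathbb N^k$, be the standard basis of $\ell^2(\mathbb N^k)$, and put $|n|=\sum n_i$. Let $a_i$ be the annihilation operators and $N_i=a_i^*a_i$. Put
$$\|u\|_{(s)}=\|(1+\textstyle\sum N_i)^{s/2}u\|,$$
and let $\mathcal S$ be the space on which all these norms are finite.

A *pencil* $P(x)$ is an $r\times q$ matrix whose entries are real linear combinations of $1,a_i,a_i^*$ and a real variable $x$. It is *homogeneous* if $1$ does not occur.

Let $g:(0,\infty)\to(0,1]$ be nondecreasing, with $g=1$ on $[1,\infty)$ and
$$g(K\sigma)\le2Kg(\sigma)\qquad(K\ge1).\tag{2}$$
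In particular $g(\sigma)\ge\sigma/2$ for $\sigma\le1$. We say that $P$ has *profile $g$ with exponent $C_0$* if the following two conditions hold for some $C$.

**(U)** Let $\sigma>0$, $D\ge1$ and $|x|\le D$. If some nonzero $u\in\mathcal S^q$ satisfies $\|P(x)u\|\le\sigma\|u\|$ and $\|u\|_{(1)}\le D\|u\|$, then $|x|\le CD^{C_0}g(\sigma)$.

**(L)** For each small $\sigma$ there is a smooth map $u:[-g(\sigma),g(\sigma)]\to\mathcal S^q$ with
$$\|u(x)\|\ge1,\qquad \|P(x)u(x)\|\le C\sigma,\qquad \|\partial_x^pu(x)\|_{(s)}\le g(\sigma)^{-p}(\log1/\sigma)^{C(p,s)}\quad(p,s\in\mathbb N).$$

**Proposition 4.** *There are $k,q,r,C_0$ and homogeneous $r\times q$ pencils $P_{e,\vartheta}$ in $k$ oscillators, with coefficients in $\mathbb Q[e,\vartheta]$, such that:*

- *the rows of $P_{e,\vartheta}(0)$ are linearly independent over $\mathbb C$;*
- *from a program for an admissible $j$ one can compute $e\in\mathbb N$ such that, for every $\vartheta\in[\frac12,1]$, the pencil $P_{e,\vartheta}$ has profile*
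$$g(\sigma)=\vartheta^{\,j(\lfloor\log_2(1/\sigma)\rfloor)}\qquad(\sigma\le1)$$
*with exponent $C_0$.*

This $g$ satisfies (2), because $j$ is nondecreasing and $1$-Lipschitz. The proof takes up the rest of this section.

### 2.1. Linearization

Let $\mathcal A$ be the algebra of operators which, together with their formal adjoints, are continuous on $\mathcal S$. By continuity and duality, for $K\in\mathcal A$ and $s\ge0$ there is $s'$ with
$$\|Ku\|_{(s)}\lesssim\|u\|_{(s')},\qquad\|Ku\|_{(-s')}\lesssim\|u\|_{(-s)}.\tag{3}$$

Call a matrix over $\mathcal A$ *realizable* if it equals $E'Q^{-1}E$. Here $E,E'$ are scalar matrices, and $Q$ is a square pencil without $x$ that is invertible over $\mathcal A$. The following facts are the standard linearization trick [Co, Ch. 7].

- Scalars are realizable. So are $a_i$ and $a_i^*$, since $a$ is an entry of $\left(\begin{smallmatrix}1&-a\\0&1\end{smallmatrix}\right)^{-1}$.
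- Sums and block matrices of realizable matrices are realized using direct sums of the pencils $Q$.
- Products are realized using $\left(\begin{smallmatrix}Q_1&-E_1E_2'\\0&Q_2\end{smallmatrix}\right)$.
- If $K=E'Q^{-1}E$ is invertible over $\mathcal A$, then so is $\left(\begin{smallmatrix}Q&E\\E'&0\end{smallmatrix}\right)$. The lower right block of its inverse is $-K^{-1}$, so $K^{-1}$ is realizable.

### 2.2. The machine

A counter machine has finitely many states and finitely many counters with values in $\mathbb N$. In each non-halting state it does one of three things: it adds $1$ to a counter; it tests a counter for zero and subtracts $1$ if it is not zero; or it emits a mark. The next state depends on the present state and on the outcome of the test.

Fix one machine with the following property. For every admissible $j$ there is $e$ such that, started with counters $(\ell,e,0,\dots,0)$, the machine emits exactly $j(\ell)$ marks. It then halts with its counters restored, after a total of $h(\ell)\le(\ell+2)^{C_j}$ steps.

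To build it, copy $\ell$ and $e$ to work counters. Simulate a universal Turing machine on program $e$ and binary input $\ell$, storing the two halves of the tape as integers [Mi]. The tape has length $O(\log(\ell+2))$. Hence the number of Turing steps, and the number of counter operations per step, are polynomial in $\ell$. Finally count the result down, emitting marks, and empty the work counters.

### 2.3. The machine as an operator

Use two oscillators $a_i,\tilde a_i$ for the $i$-th counter, and encode its value by putting both at that level. The operators
$$S_i=2a_i^*\tilde a_i^*(N_i+\tilde N_i+2)^{-1},\qquad S_i^*,\qquad O_i=1-a_i^*(N_i+1)^{-1}a_i$$
are realizable. The last is the projection onto $N_i=0$. The first raises the levels $n_i,\tilde n_i$ by one, with weight
$$\frac{2\sqrt{(n_i+1)(\tilde n_i+1)}}{n_i+\tilde n_i+2}\le1.$$
This weight equals $1$ when $n_i=\tilde n_i$.

Let $\mathcal T$ be the transition matrix of the machine, indexed by its states. An addition contributes $S_i$. The two outcomes of a test contribute $O_i$ and $S_i^*$. A mark contributes $\vartheta$. The column of the halting state is zero. Thus $\mathcal T$ sends each basis vector to a multiple, in $[0,1]$, of one basis vector, and changes $|n|$ by at most $2$.

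Add three oscillators $a_{\rm in},a_{\rm damp},a_{\rm coh}$, and put $\gamma=1-(N_{\rm damp}+2)^{-1}$. The entries of $\sum_{s\ge0}(\gamma\mathcal T)^s$ between $n$ and $n'$ vanish unless $n_{\rm damp}=n'_{\rm damp}=:\nu$. In that case, for every $p$, they are at most
$$(\nu+2)\exp\Big(-\frac{\big||n|-|n'|\big|}{2(\nu+2)}\Big)\le C_p(1+|n|)^{2p+1}(1+|n'|)^{-p}.$$
The same bound holds with $n$ and $n'$ exchanged. So the sum defines an inverse of $1-\gamma\mathcal T$ over $\mathcal A$, with bounds uniform in $\vartheta$. The same argument applies to $1-\frac12S_1^*$. Therefore
$$K_1=O_1(1-\tfrac12S_1^*)^{-1},\qquad K_2=\big((1-\gamma\mathcal T)^{-1}\big)_{\rm halt,\,start}$$
are realizable. They do not depend on $e$.

Now fix an admissible $j$ and its index $e$. The *input vector* $|\ell,\nu,p\rangle$ is the basis vector whose counters encode $(\ell,e,0,\dots,0)$ and whose three extra oscillators are at levels $\ell,\nu,p$.

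On this vector $K_1$ empties the first counter and multiplies by $2^{-\ell}$. Distinct input vectors have orthogonal images, because $N_{\rm in}$ still records $\ell$. Also
$$K_2|\ell,\nu,p\rangle=\rho_{\ell\nu}|\ell,\nu,p\rangle,\qquad\rho_{\ell\nu}=\vartheta^{j(\ell)}\Big(1-\frac1{\nu+2}\Big)^{h(\ell)}.$$

Let $J$ be the column of operators
$$N_1-N_{\rm in},\quad\tilde N_1-N_{\rm in},\quad N_2-e,\quad\tilde N_2-e,\quad N_i,\ \tilde N_i\ \ (i\ge3).$$
They are diagonal with integer eigenvalues, and their joint kernel is spanned by the input vectors. Define
$$L(x)w=\big(Jw,\ K_1w,\ xw-K_2a_{\rm coh}w\big).$$

By §2.1, $L(x)=E'Q^{-1}E+eE_1+xE_2$, where $E_1,E_2$ are scalar columns and none of $Q,E,E',E_1,E_2$ depends on $e$. The entries of $Q^{-1}$ are fixed polynomials in $\vartheta$ and in the operators and inverses used above. So the indices in (3) for $Q^{-1},K_1,K_2$ are independent of $e$ and $\vartheta$.

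Define the pencil
$$P'(x)(w,y)=(z_1,z_2)=\big(Qy-Ew,\ E'y+eE_1w+xE_2w\big).$$
Then
$$y=Q^{-1}(Ew+z_1),\qquad L(x)w=z_2-E'Q^{-1}z_1.\tag{4}$$

### 2.4. The profile of $P'$

*Proof of (L).* Take $\ell=\lfloor\log_2(1/\sigma)\rfloor$ and $\nu=h(\ell)$, so that $\rho_{\ell\nu}\ge g(\sigma)/3$. Put
$$w(x)=\sum_{p\ge0}\frac{(x/\rho_{\ell\nu})^p}{\sqrt{p!}}\,|\ell,\nu,p\rangle,\qquad y(x)=Q^{-1}Ew(x).$$
The first and third components of $L(x)w(x)$ vanish. For $|x|\le g(\sigma)$ the second has norm $2^{-\ell}\|w(x)\|\lesssim\sigma$. The derivative bounds follow from (3), since $|x/\rho_{\ell\nu}|\le3$ and $\ell,\nu$ are bounded by powers of $\log1/\sigma$.

*Proof of (U).* Write $X\ll Y$ if $X\le CD^{C'}Y$ with $C'$ independent of $e$ and $\vartheta$. Whenever we obtain $1\ll\sigma$ we are done, since then $|x|\le D\ll g(\sigma)$.

We use one elementary fact twice. If $v\neq0$ and $\|v\|_{(1)}\ll\|v\|$, then some coefficient $v_n$ satisfies $|n|\ll1$ and $\|v\|\ll|v_n|$. Indeed, half of $\|v\|^2$ is carried by the indices with $|n|\le2\|v\|_{(1)}^2/\|v\|^2$.

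Let $u=(w,y)$ be a unit vector as in (U). The fact, with (3) and (4), gives $1\ll\|w\|+\sigma$. So we may assume $1\ll\|w\|$. Applying the fact to $w$, we find $n$ with $|n|\ll1$ and $1\ll|w_n|$.

By (4), $\|L(x)w\|_{(-s)}\lesssim\sigma$ for a fixed $s$. Let $w^0$ be the projection of $w$ onto the span of the input vectors. The component $Jw$ gives $\|w-w^0\|_{(-s)}\lesssim\sigma$. So we may assume that $n$ is the index of an input vector $|\ell,\nu,p\rangle$.

By (3), replacing $w$ by $w^0$ in $K_1w$ and in $K_2a_{\rm coh}w$ causes errors $O(\sigma)$ in a fixed negative norm. Reading off one coefficient of each of the last two components of $L(x)w$, we get
$$2^{-\ell}|w_n|\ll\sigma,\qquad\big|xw_n-\rho_{\ell\nu}\sqrt{p+1}\,w_{\ell,\nu,p+1}\big|\ll\sigma.$$
Since $\rho_{\ell\nu}\le g(2^{-\ell})$, inequality (2) gives $|x|\ll\sigma+g(2^{-\ell})\ll g(\sigma)$.

### 2.5. Making the pencil homogeneous

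Write $P'(x)=P_0+P_1(x)$, with $P_0$ scalar and $P_1$ homogeneous. Add two oscillators $c_1,c_2$. Let $P''(x)$ send $u=(u_0,u_1,u_2)$ to
$$c_1u_0,\quad c_2u_0,\quad c_2u_1,\quad c_1u_2,\quad c_2^*u_1-c_1^*u_2,\quad P_1u_0+P_0c_1u_1,\quad P_1u_1+P_0c_1^*u_0.$$
If $v(x)$ satisfies (L) for $P'$, then $(v\otimes|00\rangle,v\otimes|10\rangle,v\otimes|01\rangle)$ satisfies (L) for $P''$.

For (U), let $v_0$ be the $|00\rangle$-coefficient of $u_0$, and let $v_1$ be the $|10\rangle$-coefficient of $u_1$. We claim that
$$u=(v_0\otimes|00\rangle,\ v_1\otimes|10\rangle,\ v_1\otimes|01\rangle)+O(\|P''u\|).$$

The first two components of $P''u$ give this for $u_0$. On $(\ker c_i)^\perp$ we have $\|v\|\le\|c_iv\|$ and $\|c_i^*v\|\le\sqrt2\|c_iv\|$. So the next two components allow us to assume that $u_1=\sum y_n\otimes|n0\rangle$ and $u_2=\sum y_n'\otimes|0n\rangle$. The fifth component then has squared norm
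$$\|y_1-y_1'\|^2+\sum_{n\ne1}(\|y_n\|^2+\|y'_n\|^2),$$
which proves the claim.

The last two components give $\|(P_1(x)\pm P_0)(v_0\pm v_1)\|\lesssim\|P''u\|$. For small $\sigma$, one of the vectors $v_0\pm v_1$ has norm $\gtrsim\|u\|$. Conjugation by $(-1)^{\sum N_i}$ turns $P_1(x)-P_0$ into $-P'(-x)$. So (U) for $P'$ implies (U) for $P''$.

Finally put
$$P_{e,\vartheta}(x)(u,z)=(P''(x)u+c_1z,\ c_1^*z),$$
where $z$ has one entry for each row of $P''$. Both $\|z\|$ and $\|c_1z\|$ are at most $\|c_1^*z\|$, so (U) persists. Taking $z=0$ gives (L). Each row contains a term $c_1z_i$ or $c_1^*z_i$ that occurs in no other row, so the rows are independent at $x=0$. This proves Proposition 4. ∎

## 3. From pencils to groups

Let $P$ be a homogeneous $r\times q$ pencil in $k$ oscillators, such that $P(0)$ has independent rows. Fix $m\ge1$ and put $M=m(m+1)/2$.

**The algebra $\mathfrak h$.** Let $I_0=\{1,\dots,k\}$, and let $I_1,I_2$ be two copies of $\{1,\dots,m\}$. The space $\mathfrak h_1$ has a basis consisting of $\Xi$ and the vectors $X_p,Y_p$ for $p\in I_0\sqcup I_1\sqcup I_2$. The central space $\mathfrak h_2$ has basis $Z_{pp'}=Z_{p'p}$, with $1\le p,p'\le m$. The nonzero brackets of $\mathfrak h=\mathfrak h_1\oplus\mathfrak h_2$ are
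$$[X_p,Y_{p'}]=Z_{pp'}\quad(p,p'\in I_1\ \text{ or }\ p,p'\in I_2),\qquad[X_p,Y_p]=\sum_{i=1}^mZ_{ii}\quad(p\in I_0).$$

Put $A_p=X_p+iY_p$. In a unitary representation, $A_p^*=-\bar A_p$. If $\mathfrak h_2$ acts by scalars, then $2iZ_{pp'}$ acts by the entry $T_{pp'}$ of a real symmetric matrix $T$, and
$$[A_p,A_{p'}]=0,\qquad\big([A_p,A_{p'}^*]\big)=\mathbf T:=\hbar\,1_k\oplus T\oplus T,\qquad\hbar=\operatorname{tr}T.\tag{5}$$

**The algebra $\mathfrak g$.** Let $R$ be the matrix over $\mathfrak h_1\otimes\mathbb C$ with $q$ columns and the following rows:

- the rows of $P$, with $a_p,a_p^*,x$ replaced by $A_p,-\bar A_p,-i\Xi$;
- the rows of $A_p1_q$, for each $p\in I_1$.

Let $V_1$ have basis $U_\mu,W_\mu$ for $1\le\mu\le q$, and put $w_\mu=U_\mu+iW_\mu$. Let $V_2$ be the quotient of $\mathfrak h_1\otimes V_1$ by the span of the real and imaginary parts of the tensors $\sum_\mu R_{l\mu}\otimes w_\mu$.

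Put $V=V_1\oplus V_2$ and $\mathfrak g=\mathfrak h\oplus V$. The only new nonzero brackets are given by the quotient map $\mathfrak h_1\otimes V_1\to V_2$. Then $\mathfrak g$ is a two-step algebra with layers
$$\mathfrak g_1=\mathfrak h_1\oplus V_1,\qquad\mathfrak g_2=[\mathfrak g,\mathfrak g]=\mathfrak h_2\oplus V_2.$$
It is rational when $P$ is. Let $G$ be the corresponding simply connected group.

The independence of the rows of $P(0)$ has two consequences. First,
$$q_2:=\dim V_2=2\big((2k+3m+1)q-r\big).$$
Second, the $2q$ vectors $[\Xi,U_\mu],[\Xi,W_\mu]$ are independent. Extend them to a basis of $V_2$, and declare the resulting basis of $\mathfrak g$ orthonormal. Set
$$\alpha_*=M+k+2m+\tfrac12+2q+\tfrac32q_2,\qquad b=2q+1.$$
The degree of growth $\alpha_0=\dim\mathfrak g_1+2\dim\mathfrak g_2$ satisfies
$$\alpha_0-\alpha_*-b/2=M+k+2m+\tfrac12q_2-q>0.\tag{6}$$

**Proposition 5.** *If $m$ is large enough in terms of $k,q,C_0$, and $P$ has profile $g$ with exponent $C_0$, then for small $\lambda$*
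$$(\log1/\lambda)^{-C}\lambda^{\alpha_*}g(\sqrt\lambda)^b\le F(\lambda)\le C\lambda^{\alpha_*}g(\sqrt\lambda)^b.$$

In the next two sections $\lambda$ is small and $\varepsilon=\sqrt\lambda$. Implied constants may depend on $P$ and $m$, but not on $\lambda$ or on the representation.

## 4. The upper bound

### 4.1. Two lemmas on two-step groups

Let $\pi$ be an irreducible unitary representation of $G$ on $\mathcal H$, with smooth vectors $\mathcal H^\infty$. Each $Z\in\mathfrak g_2$ acts by a scalar $i\zeta(Z)$. A one-form in $\pi$ is a linear map $\varphi:\mathfrak g\to\mathcal H^\infty$, which we extend complex-linearly. We have
$$d\varphi(X,Y)=X\varphi(Y)-Y\varphi(X)-\varphi([X,Y]),\qquad\delta\varphi=\sum X^*\varphi(X),$$
where the sum runs over the orthonormal basis.

The operator $\pi(\Delta)$ has discrete spectrum and smooth eigenvectors. Let $E_\pi$ be the span of its coclosed eigenforms with eigenvalues in $(0,\lambda^2]$. The Plancherel theorem gives
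$$F(\lambda)=\int_{\widehat G}\dim E_\pi\,d\pi;$$
see [CG] and [Ru, §3.2.2]. Every $\varphi\in E_\pi$ satisfies $\delta\varphi=0$ and $\|d\varphi\|\le\lambda\|\varphi\|$.

**Lemma 6.** *If $\varphi\in E_\pi$ has norm $1$, then*
$$|\zeta|\lesssim\lambda,\qquad\|\varphi(Z)\|\lesssim\varepsilon\quad(Z\in\mathfrak g_2),\qquad\|X\varphi\|\lesssim\varepsilon\quad(X\in\mathfrak g_1).$$

*Proof.* Put $\omega=d\varphi$. For central $Z$ we have $\omega(Z,\cdot)=i\zeta(Z)\varphi-d(\varphi(Z))$. Pairing with the coclosed form $\varphi$ gives $|\zeta(Z)|\lesssim\lambda$. The same identity then gives $\|d(\varphi(Z))\|\lesssim\lambda$.

For $Z=[X,Y]$ we have $\varphi(Z)=X\varphi(Y)-Y\varphi(X)-\omega(X,Y)$. Pair this with $\varphi(Z)$, and move $X$ and $Y$ onto $\varphi(Z)$. This gives $\|\varphi(Z)\|^2\lesssim\lambda$.

Let $X_i$ run over the basis of $\mathfrak g_1$, and put $\varphi_i=\varphi(X_i)$. Integration by parts gives
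$$\sum_{i,l}\|X_i\varphi_l\|^2=\sum_{i<l}\|X_i\varphi_l-X_l\varphi_i\|^2+\Big\|\sum_iX_i\varphi_i\Big\|^2+O(|\zeta|).$$
The first sum on the right is $O(\lambda)$ by the bound on $\varphi(Z)$. The second term is $O(\lambda^2)$ because $\delta\varphi=0$. ∎

**Lemma 7.** *Let $\kappa_i>0$, and let $\Omega\subset\mathfrak g_2^*$ be a Borel set. Consider a measurable set of representations with $\zeta\in\Omega$. Suppose that, for each of them, $E_\pi$ embeds linearly in a fixed finite power of $\mathcal H^\infty$, with $\|X_iu\|\lesssim\kappa_i\|u\|$ on the image for all basis vectors $X_i$ of $\mathfrak g_1$. Then these representations contribute $\lesssim|\Omega|\prod\kappa_i$ to $F(\lambda)$.*

*Proof.* Put $L_\kappa=\sum\kappa_i^{-2}X_i^*X_i$. By min-max, $\dim E_\pi\lesssim\operatorname{Tr}\exp(-\pi(L_\kappa))$.

Push the measure $\operatorname{Tr}\exp(-\pi(L_\kappa))\,d\pi$ forward by $\pi\mapsto\zeta$. By Fourier inversion, its density is the Fourier transform of the heat kernel of $L_\kappa$ restricted to $\exp\mathfrak g_2$. By Mehler's formula for two-step groups [Cy], this density is
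$$\mathrm{const}\cdot\prod_i\kappa_i\prod_l\frac{\beta_l}{\sinh\beta_l}\lesssim\prod_i\kappa_i.$$
Here $\pm i\beta_l$ are the nonzero eigenvalues of the matrix $\big(\kappa_i\kappa_{i'}\zeta([X_i,X_{i'}])\big)$. ∎

### 4.2. The main estimate

Fix $\pi$ with $E_\pi\ne0$ and $T\ne0$. Let $\zeta_V$ be the restriction of $\zeta$ to $V_2$, and put
$$\tau=\|T\|_{\rm op},\qquad B=\max(1,\varepsilon/\sqrt\tau).$$
By Lemma 6, $\sqrt\tau\asymp\varepsilon/B$.

**Lemma 8.** *Suppose that $B\le\lambda^{-1/20}$. Put $C_1=2C_0+5$ and $\kappa=C\varepsilon g(\varepsilon)B^{C_1}$, with $C$ a large constant. Then, for $U\in V_1$,*
$$|\zeta_V|\lesssim\varepsilon\lambda B^5,\qquad|\zeta([\Xi,U])|\lesssim\kappa\lambda B^4.$$
*Moreover, there is an injective linear map $\varphi\mapsto u'$ from $E_\pi$ to $(\mathcal H^\infty)^q$ with*
$$\|X_pu'\|+\|Y_pu'\|\lesssim\varepsilon B\|u'\|,\qquad\|\Xi u'\|\lesssim\kappa\|u'\|,\qquad\|Uu'\|\lesssim\lambda B^4\|u'\|.$$

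What matters is that the powers of $B$ do not depend on $m$.

*Proof.* The statement is unchanged when $\pi$ is replaced by its complex conjugate, which replaces $T$ by $-T$. So assume that $\tau$ is an eigenvalue of $T$. A real unit eigenvector gives a combination $A$ of the $A_p$, $p\in I_1$, with $[A,A^*]=\tau$. Hence
$$\|A^*f\|\ge\sqrt\tau\,\|f\|.\tag{7}$$

Below we use three bounded operators, $L^{-1}$, $\chi$ and $(1+\Xi/\kappa)^{-1}$. Conjugation by $\pi(G)$ only adds scalars to the operators of $\mathfrak g_1$. So the conjugates of these three operators depend smoothly, in norm, on the group element. Therefore they preserve $\mathcal H^\infty$.

Let $\varphi\in E_\pi$ have norm $1$, and put $\omega=d\varphi$.

**Step 1: removing the $\mathfrak h_1$-components.** Let $\mathcal X=\{X_p,Y_p:p\in I_1\}$, and let $\mathcal Y$ be the rest of the basis of $\mathfrak h_1$. These two sets commute. By (7), $L=\sum_{X\in\mathcal X}X^*X\gtrsim\tau$. Using $I_2$ in the same way, $\sum_{Y\in\mathcal Y}Y^*Y\gtrsim\tau$. Put
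$$f_0=L^{-1}\sum_{X\in\mathcal X}X^*\varphi(X),\qquad\psi=\varphi-df_0.$$
Then $d\psi=\omega$. For $Y\in\mathcal Y$ we have
$$\psi(Y)=L^{-1}\sum_{X\in\mathcal X}X^*\omega(X,Y).$$

For $X,X'\in\mathcal X$ we have $\|L^{-1}X^*\|\lesssim\tau^{-1/2}$ and $\|X'L^{-1}X^*\|\le1$. Thus $\|\psi(Y)\|\lesssim\lambda/\sqrt\tau$ and $\|X'\psi(Y)\|\lesssim\lambda$. It follows that $Y\psi(X')=X'\psi(Y)-\omega(X',Y)$ is $O(\lambda)$ for all $Y\in\mathcal Y$. So $\|\psi(X')\|\lesssim\lambda/\sqrt\tau$ as well. Altogether, for $X\in\mathfrak h_1$,
$$\|\psi(X)\|\lesssim\varepsilon B,\qquad\|f_0\|\lesssim B/\varepsilon,\qquad\|Xf_0\|\lesssim1.\tag{8}$$

**Step 2: the $V_1$-components.** Put $f^+_\mu=\psi(w_\mu)$ and $f^-_\mu=\psi(\bar w_\mu)$. Let $v$ be the commuting self-adjoint family $(-iU_\mu,-iW_\mu)_\mu$, and put
$$\rho=K\varepsilon B,\qquad\chi=(1+|v|^2/\rho^2)^{-1/2},$$
where $K$ is a large constant.

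We have $\||v|\chi\|\le\rho$. For $X\in\mathfrak h_1$, the commutator $[X,\chi]$ is a function of $v$, namely a directional derivative of $\chi$. As functions of $v$,
$$|[X,\chi]|\lesssim\frac{|\zeta_V|}\rho\chi,\qquad|[X,\chi^2]|\lesssim\frac{|\zeta_V|}\rho\chi^2,\qquad\frac{|\zeta_V|}\rho\lesssim\frac{\sqrt\tau}K,\tag{9}$$
with constants independent of $K$.

The relations of $\mathfrak g$ give
$$\sum_\mu\omega(R_{l\mu},w_\mu)=(Rf^+)_l-\sum_\mu w_\mu\psi(R_{l\mu}).$$
The conjugate relation $[\bar A,\bar w_\mu]=0$ gives
$$\omega(\bar A,\bar w_\mu)=-A^*f^-_\mu-\bar w_\mu\psi(\bar A).$$
Multiplying by $\chi$ and using (8), we obtain
$$\|\chi Rf^+\|+\|\chi A^*f^-\|\lesssim\lambda+\rho\varepsilon B.\tag{10}$$

Apply (7) to $\chi f^-$. By (9), we can fix $K$ so large that the commutator term is absorbed. The right side of (10) is then $O(\lambda B^2)$, and we get $\|\chi f^-\|\lesssim\varepsilon B^3$.

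Since $V$ is abelian, $\omega(w_\mu,\bar w_{\mu'})=w_\mu f^-_{\mu'}-\bar w_{\mu'}f^+_\mu$. Multiply this by $\chi^2$. With $u=\chi^2f^+$, we obtain
$$\||v|u\|\lesssim\lambda+\rho\varepsilon B^3\lesssim\lambda B^4.\tag{11}$$

**Step 3: $u$ is not small.** Since $\varphi$ is coclosed, $1=\langle\varphi,\psi\rangle$. The $\mathfrak h_1$-components contribute $O(\varepsilon B)$ by (8). The $\mathfrak g_2$-components contribute $O(\lambda B)$ by Lemma 6 and (8). Lemma 6 also gives $\|\chi^{-1}\varphi\|\lesssim1$, so the $V_1$-components contribute $O(\|\chi f^+\|+\|\chi f^-\|)$. As $\varepsilon B^3\le\lambda^{7/20}$ is small, we get $\|\chi f^+\|\gtrsim1$.

Next, $0\le1-\chi\le\chi|v|/\rho$. By (11),
$$\|\chi f^+-u\|\le\||v|u\|/\rho\lesssim\varepsilon B^3.$$
Hence $\|u\|\gtrsim1$.

**Step 4: $u$ almost solves $Ru=0$.** For $X\in\mathfrak h_1$,
$$Xf^+_\mu=X\varphi(w_\mu)-w_\mu Xf_0-[X,w_\mu]f_0.$$
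Lemma 6, (8) and (9) now give
$$\|Xu\|\lesssim\varepsilon B\|u\|.\tag{12}$$

The uncertainty inequality $|\zeta([X,U])|\,\|u\|^2\le2\|Xu\|\,\|Uu\|$, with (11) and (12), gives $|\zeta_V|\lesssim\varepsilon\lambda B^5$. This improves the last bound in (9) to $|\zeta_V|/\rho\lesssim\lambda B^4$. With (10) we conclude that
$$\|Ru\|\lesssim\lambda B^4\|u\|.\tag{13}$$

**Step 5: applying (U).** Suppose that $T$ has an eigenvalue $-\tau'<0$. The corresponding combination $A'$ of the $A_p$, $p\in I_1$, satisfies $\|A'u\|^2\ge\tau'\|u\|^2$. By (13),
$$\tau'\lesssim\lambda^2B^8\lesssim\tau\lambda B^{10}\le\tau\sqrt\lambda.$$
So in all cases $\tau/2\le\hbar\le m\tau$.

By the Stone–von Neumann theorem, $\mathcal H=\ell^2(\mathbb N^k)\otimes\mathcal K$ with $A_p=\sqrt\hbar\,a_p$ for $p\in I_0$. The self-adjoint operator $x=-i\Xi/\sqrt\hbar$ acts on $\mathcal K$, and the first $r$ rows of $R$ act as $\sqrt\hbar\,P(x)$. By (12) and (13),
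$$\|P(x)u\|\lesssim\varepsilon B^5\|u\|,\qquad\|u\|_{(1)}+\|xu\|\lesssim B^2\|u\|.$$

Realize $\mathcal K$ as an $L^2$ space on which $x$ is a multiplication operator. Then $u$ becomes a function with values in $\mathcal S^q$ almost everywhere. By Chebyshev's inequality, the hypotheses of (U) hold, with $\sigma\asymp\varepsilon B^5$ and $D\asymp B^2$, on a set carrying $99\%$ of $\|u\|^2$.

By (U) and (2), $|x|\lesssim B^{C_1}g(\varepsilon)$ on this set. Since $\sqrt\hbar\lesssim\varepsilon$, at least $99\%$ of $\|u\|^2$ lies in the spectral subspace $|\Xi|\le\kappa$.

**Step 6: conclusion.** Let $c=\zeta([\Xi,U])\ne0$. The unitary $\pi(\exp sU)$ translates the spectrum of $-i\Xi$ by $\pm sc$. Taking $s=3\kappa/|c|$, Step 5 gives
$$\tfrac12\|u\|\le\|\pi(\exp sU)u-u\|\le s\|Uu\|.$$
So $|c|\lesssim\kappa\lambda B^4$.

Put $u'=(1+\Xi/\kappa)^{-1}u$, which depends linearly on $\varphi$. By Step 5, $\|u'\|\gtrsim\|u\|\gtrsim1$. Also $\|\Xi u'\|\le\kappa\|u\|$. The resolvent commutes with $X_p$ and $Y_p$, and its commutator with $U$ has norm at most $|c|/\kappa\lesssim\lambda B^4$. The remaining bounds therefore follow from (11) and (12). ∎

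### 4.3. Summation

The representations with $T=0$ or $B>\lambda^{-1/20}$ have $\|T\|\le\lambda^{11/10}$. By Lemmas 6 and 7, they contribute $O(\lambda^{11M/10})$ to $F(\lambda)$.

Divide the other representations into dyadic ranges of $B$. In one range, Lemma 8 confines $\zeta$ to a set of volume
$$\lesssim(\lambda B^{-2})^M(\kappa\lambda B^4)^{2q}(\varepsilon\lambda B^5)^{q_2-2q}.$$
Lemma 7 bounds the contribution of the range by this volume times $(\varepsilon B)^{2k+4m}\,\kappa\,(\lambda B^4)^{2q}$. The product is
$$\lesssim\lambda^{\alpha_*}g(\varepsilon)^b\,B^{M'-2M},\qquad M'=bC_1+2k+4m+6q+5q_2.$$

Both $M'$ and $\alpha_*-M$ are bounded by linear functions of $m$ whose coefficients depend only on $k,q,C_0$. But $M$ is quadratic in $m$. So we can choose $m$ with
$$2M>M',\qquad 11M/10\ge\alpha_*+b/2.$$
The dyadic sum then converges. The term $\lambda^{11M/10}$ is absorbed because $g(\varepsilon)\ge\varepsilon/2$. This proves the upper bound in Proposition 5.

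## 5. The lower bound

We construct one test form on $G$. Write $g=g(\varepsilon)$ and $\Lambda=\log1/\lambda$. Let $u(x)$ be given by (L) with $\sigma=\varepsilon$.

**A function on $H$.** Write $H=\exp\mathfrak h=H_0\times\mathbb R$, where the last factor is generated by $\Xi$. For $T>0$, define a representation $\pi_T$ of $H_0$ on $\ell^2(\mathbb N^{k+2m})$ by
$$A_p=\sum_{p'}(\mathbf T^{1/2})_{pp'}a_{p'},$$
with $\mathbf T$ as in (5). Fix a nonzero $\eta\in C_c^\infty$ supported in $\{(T,\xi):T>0,\ \hbar>1,\ |\xi|<1\}$. Define $\Phi:H\to\mathbb C^q$ by
$$\Phi(h,s)=\iint\eta(T,\xi)\exp(i\xi s)\,\Big\langle\pi_T(h)\big(u(g\xi/\sqrt\hbar)\otimes|0\rangle\big),\,|0\rangle\Big\rangle\,dT\,d\xi.$$

We use two standard facts about the matrix coefficient $\langle\pi_T(\cdot)y,|0\rangle\rangle$ of a Schwartz vector $y$ [Fo, §1.4]. As a function of the horizontal variables it is Schwartz, with each seminorm bounded by some $\|y\|_{(s)}$. Its $L^2$ norm in those variables is $\asymp\|y\|$.

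Here $T$ ranges over a compact set. It enters $\pi_T$ through a smooth linear change of the horizontal variables and through the central character. So $\Phi$ is a Fourier transform in $(T,\xi)$ of a function that is smooth and compactly supported in those variables and Schwartz in the others. Condition (L) and Plancherel's theorem give:

- each Schwartz seminorm of $\Phi$ is at most a power of $\Lambda$;
- $\|\Phi\|_2\gtrsim1$;
- the function $\Psi$, defined like $\Phi$ with $u(x)$ replaced by $\sqrt\hbar\,P(x)u(x)$, satisfies $\|\Psi\|_2\lesssim\varepsilon$.

**Rescaling.** Use coordinates $\exp(y)\cdot(h,s)$ on $G$, with $y\in V$ and exponential coordinates on $H_0$. Introduce new coordinates by multiplying the old ones by the following factors.

| Direction | Factor |
|---|---|
| $X_p,\ Y_p$ | $\varepsilon$ |
| $\Xi$ | $\varepsilon g$ |
| $\mathfrak h_2$ and $V_1$ | $\lambda$ |
| $[\Xi,U_\mu],\ [\Xi,W_\mu]$ | $\lambda\varepsilon g$ |
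| the other basis vectors of $V_2$ | $\lambda\varepsilon$ |

The Jacobian is $\mathcal J=\lambda^{\alpha_*}g^b$.

The left-invariant fields of $\mathfrak h$ act only on $(h,s)$. The field of $U\in V$ is the derivative in $y$ along $U+[\log h,U]+s[\Xi,U]$. So in the new coordinates the fields
$$X/\varepsilon\quad(X\in\mathfrak h_1),\qquad Z/\lambda\quad(Z\in\mathfrak h_2\oplus V)\tag{14}$$
are polynomial vector fields whose coefficients are bounded independently of $\lambda$.

Let $f$ be the function given in the new coordinates by $\Phi(h,s)\beta(y)$, where $\beta\ne0$ is a fixed bump function. The rows $A_p$, $p\in I_1$, annihilate $f$, since they annihilate the vacuum. The other rows of $R$ send $f$ to $\varepsilon\Psi\beta$. Hence
$$\|Rf\|_2^2\lesssim\lambda^2\mathcal J^{-1}.$$

**The form.** Put
$$\varphi|_{\mathfrak h}=0,\qquad\varphi(w_\mu)=f_\mu,\qquad\varphi(\bar w_\mu)=0.$$
Define $\mathcal D(X\otimes U)=X\varphi(U)$ on $\mathfrak h_1\otimes V_1$. Fix a linear section $\iota:V_2\to\mathfrak h_1\otimes V_1$, and put $\varphi|_{V_2}=\mathcal D\circ\iota$. For $X\in\mathfrak h_1$ and $U\in V_1$,
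$$d\varphi(X,U)=\mathcal D\big(X\otimes U-\iota[X,U]\big).$$
The argument of $\mathcal D$ is a relation. So $d\varphi(X,U)$ is a linear combination of the entries of $Rf$.

Every other component of $d\varphi$, and also $\delta\varphi$, is a sum of derivatives of $f$. Each term contains either a field of $\mathfrak h_2\oplus V$ or two fields of $\mathfrak h_1$, so by (14) it carries a factor $\lambda$. Therefore
$$\|\varphi\|_2^2\gtrsim\mathcal J^{-1},\qquad\|\varphi\|_1\le\Lambda^C\mathcal J^{-1},\qquad\langle\Delta\varphi,\varphi\rangle\le\tfrac12(\lambda\Lambda^C)^2\|\varphi\|_2^2.$$

**Conclusion.** We finish with Nash's argument. Let $\Pi$ be the spectral projection of $\Delta$, on all one-forms, for $[0,\lambda'^2]$, where $\lambda'=\lambda\Lambda^C$. The kernel of a positive invariant operator is bounded by its trace on the diagonal. For $\Pi$ this trace is $F(\lambda')+F_0(\lambda')$, where $F_0$ is the spectral density on functions. This uses the absence of $L^2$ harmonic forms [Ru, §1]. Thus
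$$\tfrac12\|\varphi\|_2^2\le\langle\Pi\varphi,\varphi\rangle\le\big(F(\lambda')+F_0(\lambda')\big)\|\varphi\|_1^2.$$

Since $F_0(\lambda')\lesssim\lambda'^{\alpha_0}$ [VSC], this term is negligible by (6). We obtain
$$F(\lambda\Lambda^C)\gtrsim\Lambda^{-2C}\lambda^{\alpha_*}g(\sqrt\lambda)^b.$$
By (2), replacing $\lambda$ by $\lambda'$ on the right costs only a further power of $\Lambda$. This completes the proof of Proposition 5. ∎

## 6. Proofs of the theorems

**Proof of Theorem 3.** Apply Proposition 5 to the pencils $P_{e,1/2}$ of Proposition 4. The numbers $k,q,r,C_0$ do not depend on $e$. Hence neither do $m$, $\alpha_*$, $b$, or the dimensions of the two layers. Rational structure constants are computed from $e$ by linear algebra. This gives the bounds on $F$.

For $\Theta$, the lower bound follows from $\Theta(\lambda^{-2})\ge\exp(-1)F(\lambda)$. For the upper bound write
$$\Theta(\lambda^{-2})=\int_0^\infty2K\exp(-K^2)F(K\lambda)\,dK.$$
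Apply the bound on $F$, together with (2), where $K\lambda$ is small. The rest of the integral is exponentially small. ∎

Theorem 3 shows that both quotients in (1), with $t=\lambda^{-2}$, equal
$$\alpha_*+\frac b2\cdot\frac{j(\ell)}\ell+o(1).\tag{15}$$

**Lemma 9.** *For every computable sequence of rationals $\theta_i\in[0,1]$ there is an admissible $j$ such that $j(\ell)/\ell$ has the same lower and upper limits as $\theta_i$.*

*Proof.* Fix a Turing machine that prints the sequence, completing at most one term per step. Let $\theta(n)$ be the last term completed within $\lfloor\log_2\log_2n\rfloor$ steps. Put $\theta(n)=0$ if there is no such term or if $n=1$. Define
$$j(\ell)=\Big\lfloor\sum_{n=1}^\ell\theta(n)\Big\rfloor.$$
Its increments are $0$ or $1$. The terms have a common denominator with $O((\log\log\ell)^2)$ bits, so $j$ is admissible.

The lower and upper limits of the averages of $\theta(n)$ lie between those of $\theta_i$. Conversely, $\theta(n)=\theta_i$ on an interval $[n_i,n_i^2)$ with $n_i\to\infty$. At the end of that interval the average is $\theta_i+o(1)$. ∎

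**Proof of Theorem 2.** For (a), apply Lemma 9 to the sequence $0,1,0,1,\dots$. By (15), the lower and upper limits are $\alpha_*$ and $\alpha_*+b/2$. The group has a lattice because its Lie algebra is rational.

For (b), take any Turing machine. Let $j(\ell)$ be the number of $n\in[1,\ell]$ such that the machine halts within $\log_2n$ steps. This function is admissible, and its index $e$ is computable from the machine.

Rescale a rational basis of $\mathfrak g_e$ so that the structure constants are even integers. Its integer span is then a lattice $\Gamma_e$ for the product $X+Y+\frac12[X,Y]$, and a presentation of $\Gamma_e$ can be written down from these constants.

By (15), $\alpha_1(\Gamma_e)=\alpha_*+b/2$ if the machine halts, and $\alpha_1(\Gamma_e)=\alpha_*$ otherwise. Since $b/2>1$, an algorithm as in (b) would solve the halting problem. ∎

**Proof of Theorem 1.** The implication (2)⇒(1) is trivial.

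*(3)⇒(2).* Let $\alpha=\liminf x_i$. Choose an integer $n\ge0$ with $\alpha-\alpha_*-n\in[0,1)$. Let $\theta_i$ be the point of $[0,1]$ nearest to $2(x_i-\alpha_*-n)/b$. Lemma 9 and (15) give a rational two-step group $G$ with $\alpha_1(G)=\alpha-n$. If $x_i$ converges, so do the quotients in (1).

Let $\Theta_0$ be the heat trace on functions. The heat trace on all one-forms is $\Theta+\Theta_0$. The product formula for heat kernels therefore gives
$$\Theta^{G\times\mathbb R^n}(t)=(4\pi t)^{-n/2}\big(\Theta^G(t)+n\,\Theta_0^G(t)\big).$$
The term $\Theta_0^G\asymp t^{-\alpha_0/2}$ is negligible by (6). So a lattice in $G\times\mathbb R^n$ has the required properties.

*(1)⇒(3).* Triangulate the nilmanifold, and let $n_0$ be the number of vertices. Let $\partial$ be the coboundary on $\ell^2$ one-cochains of the universal cover. It is a matrix over $\mathbb Z\Gamma$.

The $L^2$-Betti numbers vanish, so $\dim_\Gamma\ker\partial=n_0$. Let $F_\partial$ be the spectral density function of $\partial$ with the kernel removed. By the equality of the analytic and cellular invariants [GS; Lü, Ch. 2], its exponent at $0$ is $\alpha_1(\Gamma)$.

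Fix an integer $K\ge2\|\partial\|^2$, and put
$$p_n=\operatorname{tr}_\Gamma(1-\partial^*\partial/K)^n-n_0=\int_{(0,\infty)}(1-\lambda^2/K)^n\,dF_\partial(\lambda).$$
These numbers are positive rationals. They are computable because $\Gamma$ has solvable word problem. The integrand lies between $\exp(-2n\lambda^2/K)$ and $\exp(-n\lambda^2/K)$. As in (1),
$$\alpha_1(\Gamma)=\liminf_{n\to\infty}\frac{-2\log p_n}{\log n}.$$
Rational approximations of these quotients to within $1/n$ form the required sequence.

*Lie groups without lattices.* Take $j(\ell)=\ell$ and $\vartheta=2^{-\theta}$, for any real $\theta\in[0,1]$. Then $g(\sigma)\asymp\sigma^\theta$, and Propositions 4 and 5 give $\alpha_1(G)=\alpha_*+b\theta/2$. Products with $\mathbb R^n$ give every real number $\ge\alpha_*$. ∎
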